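# Optimal Reachability Labeling Schemes for Planar Digraphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We study reachability labeling schemes for planar digraphs and give a scheme of size $O(\log n)$, which is optimal up to a constant factor. This improves the $O(\log^2 n)$ bound of [Thorup, JACM 04]. It settles a question left open by [Blake, Micek and Trotter, 22], who obtained size $O(\log n)$ for planar digraphs with a single source. Our scheme applies differential sizing on a separator tree, the technique that [Adjiashvili and Rotbart, 14] used for adjacency in bounded degree graphs. We also obtain optimal schemes for digraphs of bounded genus, and induced-universal digraphs of polynomial size for transitive closures of planar digraphs.

## 1 Introduction

A labeling scheme stores a graph in its vertices. An *encoder* gives every vertex a binary string, its *label*, and a *decoder* answers a query about two vertices from their two labels alone. The *size* of the scheme is the length of its longest label.

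For digraphs the most basic query beyond adjacency is *reachability*: is there a directed path from $u$ to $v$? Already a directed path on $n$ vertices needs $n$ distinct labels, and hence size $\Omega(\log n)$. For planar digraphs, Thorup [14] gave a scheme of size $O(\log^2 n)$. To the best of our knowledge this bound has not been improved, and whether $O(\log n)$ bits suffice is stated as an open problem in [3].

Our main result answers this question.

**Theorem 1.** *Planar digraphs with at most $n$ vertices admit a reachability labeling scheme of size $O(\log n)$, with decoding complexity $O(\log n)$.*

Thorup's labels store a position of $\log n$ bits at each of $\log n$ levels of a separator tree. We give the fields of a label different lengths, and build the separator tree so that short fields suffice. A single field may still take $\Theta(\log n)$ bits, but planarity forces the lengths to add up to $O(\log n)$. The only earlier labeling scheme that we use as a black box is the single-source scheme of [3].

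Table 1 lists the known bounds and Table 2 lists ours. Section 2 presents the scheme, and Section 3 derives two consequences. *All proofs are given in Appendix A.*

**Table 1.** Known reachability labeling schemes for digraphs with at most $n$ vertices.

| Family | Upper bound | Lower bound | Ref. |
|---|---|---|---|
| Planar, one source and one sink on a common face | $O(\log n)$ | $\Omega(\log n)$ | [11] |
| Bounded treewidth | $O(\log n)$ | $\Omega(\log n)$ | [9] |
| Planar, one source | $O(\log n)$ | $\Omega(\log n)$ | [3] |
| Planar | $O(\log^2 n)$ | $\Omega(\log n)$ | [14] |
| All digraphs | $n/4+o(n)$ | $n/4-o(n)$ | [4] |

**Table 2.** Results of this paper.

| Family | Upper bound | Tight up to a constant factor | Ref. |
|---|---|---|---|
| Planar | $O(\log n)$ | yes | Thm. 1 |
| Genus $g$ | $O((g+1)\log n)$ | for fixed $g$ | Cor. 17 |

### 1.1 Previous Work

Kameda [11] showed that two linear orders describe reachability in a planar acyclic digraph with one source and one sink on a common face. Thorup [14] handled all planar digraphs by cutting them into layers and then recursively along directed paths. We use both of his decompositions. Holm, Rotenberg and Thorup [10] gave a centralized oracle with linear space and constant query time, which does not yield short labels. Their observation that only a few projections of a vertex onto a separator matter is a precursor of our counting arguments.

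Nešetřil and Pudlák [13] asked whether planar posets have bounded Boolean dimension. Bounded Boolean dimension gives labels of size $O(\log n)$. It was established for cover graphs of bounded treewidth by Felsner, Mészáros and Micek [9], and for planar cover graphs with a unique minimal element by Blake, Micek and Trotter [3]. Our labels do not bound the Boolean dimension, so we do not answer the question of [13].

For adjacency, size $(1+o(1))\log n$ is known for planar graphs [6] and for all proper minor-closed classes [7]. Earlier, Adjiashvili and Rotbart [1] reached $\log n+O(1)$ for bounded degree outerplanar graphs. They combined the tree embedding of Bhatt, Chung, Leighton and Rosenberg [2] with differential sizing, which goes back to Thorup and Zwick [15]. This combination is our starting point.

### 1.2 Preliminaries

We write $u\leadsto v$, and say that $u$ *reaches* $v$, if there is a dipath from $u$ to $v$. Every vertex reaches itself. Words such as planar, connected, tree and face refer to the underlying simple graph. In a rooted tree every node is its own ancestor, and a *root path* is a path starting at the root. Logarithms are binary, and all hidden constants are absolute.

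The decoder is the same for all input graphs and runs on a word RAM. Concatenation $\circ$ is self-delimiting, which costs a constant factor in length. We do not optimize the constants or the running time of the encoder.

A poset has *Boolean dimension* at most $d$ if there are $d$ linear orders on it such that, for distinct $x,y$, whether $x<y$ is a Boolean function of the $d$ comparisons between $x$ and $y$.

**Theorem 2** (Blake, Micek and Trotter [3]). *Every poset with a planar cover graph and a unique minimal element has Boolean dimension at most 13. Consequently, planar acyclic digraphs in which one vertex reaches all others admit a reachability labeling scheme of size $O(\log n)$.*

A label in this scheme consists of 13 ranks and a truth table, so decoding takes constant time.

## 2 $O(\log n)$ Labeling Scheme for Planar Digraphs

### 2.1 Our Methods

The scheme of [1] rests on two ideas. First, the separator tree of [2] evenly splits the vertices that are waiting to be placed, so each of them is placed soon after it starts waiting. Second, every field of a label gets only as many bits as its level requires, and only the sum of the lengths is bounded.

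We adapt both ideas. A vertex has to store one piece of information for each of its ancestors in a separator tree. The piece for level $i$ is typically determined by the ancestor of the vertex at some level $k\ge i$, up to a small number of choices. We call $k-i$ its *age*. Splitting in the manner of [2] lets us encode a piece of age $a$ with $O(a+1)$ bits. Planarity implies that at every level only $O(1)$ pieces are still undetermined. Hence the ages add up to $O(\log n)$.

We use this argument twice, once for a single component of a layer (Section 2.4) and once to combine the components (Section 2.5).

### 2.2 Layers and Regions

**Definition 3.** A *two-layer graph* is a planar acyclic digraph $G$ with a partition $V(G)=A\cup B$ and a *root* $r\in B$ such that:

- $r$ has no incoming arc and reaches every vertex of $B$;
- no arc goes from $B$ to $A$;
- every vertex of $A$ reaches a vertex of $B$.

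The components of $G[A]$ are *islands*. The arcs from $A$ to $B$ are *ports*.

**Theorem 4.** *Two-layer graphs with at most $n$ vertices have labels of size $O(\log n)$ from which $u\leadsto v$ can be decided in time $O(\log n)$, for every vertex $u$ and every $v\in B$.*

The following reduction is Thorup's layering [14].

**Lemma 5.** *Theorem 4 implies Theorem 1.*

Let $H$ be a plane triangulation with a rooted spanning tree $T$. The duals of the non-tree edges form a tree $T^*$ of maximum degree at most three on the faces of $H$. Deleting the dual of a non-tree edge from $T^*$ separates the faces inside its fundamental cycle from those outside.

**Definition 6.** A *region* is a set $x$ of faces that induces a subtree of $T^*$ and has at most three *boundary edges*, that is, non-tree edges with exactly one incident face in $x$. The *frame* $S(x)$ is the union of the at most six root paths that end at ends of boundary edges. A vertex is *exterior* to $x$ if it lies in $S(x)$ or on a face outside $x$. Otherwise it is *interior* to $x$.

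**Lemma 7.** *There is a constant $b$ such that the following hold for every region $x$.*

1. *A path in $H$, possibly trivial, from a vertex of a face in $x$ to a vertex of a face outside $x$ meets $S(x)$. In particular, every exterior neighbor of an interior vertex lies in $S(x)$.*
2. *Every ancestor in $T$ of an exterior vertex is exterior.*
3. *If a region $y$ is contained in $x$ or disjoint from $x$, then all vertices of $S(x)$ are exterior to $y$. If $y\subseteq x$, then every vertex interior to $y$ is interior to $x$.*
4. *If $x$ has at least two faces, then for any two nonnegative weightings of its faces, $x$ can be partitioned into at least 2 and at most $b$ regions. Each of them is a single face or has at most a quarter of the weight of $x$ in both weightings.*

Start from the set of all faces and apply part 4 until single faces remain. This gives a rooted tree of regions, which we call a *hierarchy*. Its root has *level* 0. The *address* of a node is the sequence of child indices leading to it, and takes $O(1)$ bits per level.

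### 2.3 Warm-Up: an $O(\log^2 n)$ Labeling Scheme

We recall the scheme of [14]. In a two-layer graph, take an out-tree of $G[B]$ rooted at $r$, and let the parent of every vertex of $A$ be the head of one of its outgoing arcs. We call the result a *layered spanning tree*. Each of its root paths consists of a dipath in $B$ followed by a reversed dipath in $A$.

Triangulate the graph and build a hierarchy of depth $O(\log n)$. Every vertex is assigned to one of its faces, and considers the frames of all children of the ancestors of that face. For each dipath in these frames it records the first vertex that it reaches and the last vertex that reaches it. A query compares two such positions. The size is $O(\log^2 n)$ because every level pays for a full position.

### 2.4 The Encoder for a Single Island

In this section $G$ is a two-layer graph with exactly one island $F$, and we call $F$ and $B$ its *layers*. We are also given a *weight function* $\varphi$, that is, a positive function on $V(G)$ with sum at most 1. Our goal is a label of $O(1+\log(1/\varphi(w)))$ bits for every vertex $w$. Let $T$ be a layered spanning tree, and let $H$ be a plane triangulation on $V(G)$ containing $G$.

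#### 2.4.1 Traces and Tracks

The *trace* $D(w)$ of $w\in F$ is the set of ports whose tail $w$ reaches. The trace of $w\in B$ is the set of ports whose head reaches $w$. For $u\in F$ and $v\in B$ we have
$$u\leadsto v\iff D(u)\cap D(v)\ne\emptyset .$$

Both layers are connected, so the duals of the edges of $H$ between them form a simple cycle. This orders the ports cyclically. We assign every port to the face that follows it on this cycle, so each face gets at most one port. We also cut the cyclic order at an arbitrary place to obtain a linear order. Let $Z(x)$ be the set of ports assigned to faces of a region $x$. The maximal intervals of $Z(x)$ in the linear order are the *pieces* of $x$.

Each root path in $S(x)$ has a part in $B$ and possibly a part in $F$. These parts are the *tracks* of $x$. If $x$ is a single face, its three vertices count as three additional one-vertex tracks. The deepest vertex of a track $P$ is its *top*.

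Along a track, traces grow with the depth in $T$, so they form a chain under inclusion. Let $C(P)$ be the trace of the top. For $e\in C(P)$, let $D_P(e)$ be the smallest trace on $P$ that contains $e$.

**Lemma 8.**

1. *If $w$ and $w'$ are in the same layer, then no four ports alternate, in the cyclic order, between $D(w)$ and $D(w')\setminus D(w)$.*
2. *Every region has at most four pieces.*
3. *Let $e\in D(w)$. Suppose that $w$ is exterior to $x$ and $e\in Z(x)$, or that $w$ lies on a face of $x$ and $e\notin Z(x)$. Then some track of $x$ in the layer of $w$ has a vertex $p$ with $e\in D(p)\subseteq D(w)$.*

#### 2.4.2 Ladders and Blocks

**Lemma 9.** *For every track $P$ of a region $x$, the set $C(P)\cap Z(x)$ can be partitioned into $O(1)$ sets of the form $C(P)\cap J$, where $J$ is an interval inside a piece of $x$. Each of these sets can be read, in one of the two directions, so that the sets $D_P(e)$ are non-increasing.*

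We fix these ordered sets and call them the *ladders* of $x$. A ladder $\Lambda$ remembers its track $P$, and we write $D_\Lambda(e)$ for $D_P(e)$. The *tail* $\Lambda[e]$ consists of $e$ and all later ports of $\Lambda$. Thus $\Lambda[e]\subseteq D_\Lambda(e)$.

The next lemma says that, apart from one of a constant number of fixed sets, a tail is inherited by a *single* child.

**Lemma 10.** *In any hierarchy one can designate $O(1)$ subsets of each ladder $\Lambda$, including $\Lambda$ itself, as* basic blocks *so that the following holds. Let $\Lambda$ be a ladder of a non-leaf node $y$, and let $e\in\Lambda$. Then there are a basic block $K$ of $\Lambda$ and a ladder $\Lambda'\ni e$ of a child of $y$ with*
$$\Lambda[e]\subseteq K\cup\Lambda'[e],\qquad K\subseteq D_\Lambda(e),\qquad D_{\Lambda'}(e)\subseteq D_\Lambda(e).$$

A tail can therefore be described by one path down the hierarchy. We next make these paths short.

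#### 2.4.3 Constructing the Hierarchy

Let $t$ be a vertex exterior to a region $y$. In each ladder $\Lambda$ of $y$, take the first port $e$ with $D_\Lambda(e)\subseteq D(t)$, if there is one. These $O(1)$ ports are the *anchors* of $(t,y)$. They do not depend on how $y$ is subdivided.

**Lemma 11.** *There is a hierarchy, with $O(1)$ ports* pinned *at each node, that has the following properties.*

1. *Every vertex $w$ lies on a face whose leaf has level at most $1+\log(1/\varphi(w))$.*
2. *Let $x$ be a node of level $k$, and let $t$ be the top of a track of $x$. Let $y$ be a sibling of the level-$i$ ancestor of $x$, where $1\le i\le k$, and let $e$ be an anchor of $(t,y)$. Then the path from $y$ towards the leaf containing $e$ meets, within $O(k-i+1)$ steps, a leaf or a node at which $e$ is pinned.*

We fix this hierarchy. The *blocks* of a node $y$ are the basic blocks of its ladders, together with all tails $\Lambda[e]$ where $\Lambda$ is a ladder of $y$ and $e\in\Lambda$ is pinned at $y$. Every node $y$ has $O(1)$ blocks, and they are subsets of $Z(y)$.

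#### 2.4.4 Differential Sizing

**Lemma 12.** *For every vertex $w$ there is a set $N(w)$ of $O(1+\log(1/\varphi(w)))$ nodes, closed under taking ancestors, with the following property. Every port of $D(w)$ lies in a block $K\subseteq D(w)$ of a node of $N(w)$.*

The label of $w$ lists the nodes of $N(w)$ in preorder. For each node it stores $b$ bits saying which children belong to $N(w)$. For each block $K$ of the node it stores two more bits, saying whether $K\subseteq D(w)$ and whether $K\cap D(w)\neq\emptyset$. Blocks thus play the role of the hubs of a 2-hop labeling [5], and their names are implicit in the shape of $N(w)$.

**Lemma 13.** *These labels have $O(1+\log(1/\varphi(w)))$ bits. From the labels of $u\in F$ and $v\in B$ one can decide $u\leadsto v$ in time linear in their length.*

### 2.5 The Encoder for Many Islands

Now let $G$ be any two-layer graph with at least one island. Contract every island to a single vertex, and call the resulting plane digraph $G^\circ$. Take a layered spanning tree of $G^\circ$, in which the islands are leaves. Triangulate, and build a hierarchy with unit weights on the faces, so that its depth is $O(\log n)$. This hierarchy is unrelated to those of Section 2.4.

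For a vertex $w$ of $G^\circ$, let $x(w)$ be the deepest node to which $w$ is interior. By Lemma 7(3), $w$ is interior to exactly the ancestors of $x(w)$. The *rails* of a node $x$ are the at most six dipaths obtained by restricting the root paths of $S(x)$ to $B$. A dipath in $B$ is *$F$-confined* if all its vertices are interior to $x(F)$.

#### 2.5.1 Proxies

A vertex $v\in B$ cannot afford a full label for each island near it. Instead it stores the labels of a few vertices that reach it and have large weight.

**Lemma 14.** *Every node equals $x(F)$ for $O(1)$ islands $F$. Moreover, one can choose*

- *for every island $F$, a weight function $\varphi_F\ge 1/(2n)$ on $F\cup B$, and*
- *for every $v\in B$ and every island $F$ such that $x(F)$ is an ancestor of $x(v)$, a set $X(v,F)\subseteq B$ of $O(1)$* proxies,

*so that the following hold.*

1. *Every proxy in $X(v,F)$ reaches $v$.*
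2. *If the head $h$ of a port of $F$ has an $F$-confined dipath to $v$, then $h$ reaches a proxy in $X(v,F)$.*
3. *For every $v\in B$,*
$$\sum_F\ \sum_{s\in X(v,F)}\bigl(1+\log(1/\varphi_F(s))\bigr)=O(\log n).$$

#### 2.5.2 The Final Labels

Let $\mathcal M$ be the labeling of $G[B]$ given by Theorem 2. Let $\mathcal L_F$ be the labeling of $G[F\cup B]$ given by Lemma 13 with weights $\varphi_F$. Number the islands at each node, and let $\mathrm{idx}(F)$ be the number of $F$. Every label starts with a bit saying whether its vertex is in $A$ or in $B$.

For a vertex $u$ of an island $F$, let $z_1,\dots,z_j$, with $j\le6$, be the first vertices that $u$ reaches on the rails of $x(F)$, omitting rails that it does not reach. Set
$$\mathcal L(u)=\mathrm{address}(x(F))\circ \mathrm{idx}(F)\circ\mathcal M(z_1)\circ\cdots\circ\mathcal M(z_j)\circ\mathcal L_F(u).$$
For $v\in B$, set
$$\mathcal L(v)=\mathrm{address}(x(v))\circ\mathcal M(v)\circ\bigl(\mathcal L_F(s)\bigr)_{F,\ s\in X(v,F)},$$
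where the last part is grouped by the level of $x(F)$ and by $\mathrm{idx}(F)$. By Lemmas 13 and 14, both kinds of label have $O(\log n)$ bits.

### 2.6 Decoding

Let $v\in B$. If $u\in B$, the decoder compares $\mathcal M(u)$ with $\mathcal M(v)$. If $u$ lies in an island $F$, the decoder performs two tests.

1. It uses $\mathcal M$ to check whether some $z_i$ reaches $v$.
2. If the address of $x(F)$ is a prefix of the address of $x(v)$, it uses $\mathcal L_F$ to check whether $u$ reaches a proxy in $X(v,F)$.

It reports **true** if either test succeeds, and **false** otherwise.

**Lemma 15.** *The decoder is correct and runs in time $O(\log n)$.*

Graphs without islands are covered by Theorem 2. This proves Theorem 4, and Theorem 1 follows by Lemma 5.

## 3 Universal Digraphs and Digraphs of Bounded Genus

The correspondence of Kannan, Naor and Rudich [12] between labeling schemes and induced-universal graphs gives our first consequence. Thorup's scheme gives $n^{O(\log n)}$ vertices here.

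**Corollary 16.** *For every $n$ there is a digraph with $n^{O(1)}$ vertices that contains the transitive closure of every $n$-vertex planar digraph as an induced subdigraph.*

The scheme also extends to surfaces.

**Corollary 17.** *Digraphs of orientable genus at most $g$ with at most $n$ vertices admit a reachability labeling scheme of size $O((g+1)\log n)$.*

## References

[1] D. Adjiashvili and N. Rotbart. Labeling schemes for bounded degree graphs. ICALP 2014. arXiv:1404.0588.

[2] S. N. Bhatt, F. R. K. Chung, F. T. Leighton and A. L. Rosenberg. Universal graphs for bounded-degree trees and planar graphs. *SIAM J. Discrete Math.* 2, 1989.

[3] H. S. Blake, P. Micek and W. T. Trotter. Boolean dimension and dim-boundedness: planar cover graph with a zero. arXiv:2206.06942, 2022.

[4] M. Bonamy, L. Esperet, C. Groenland and A. Scott. Optimal labelling schemes for adjacency, comparability, and reachability. STOC 2021.

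[5] E. Cohen, E. Halperin, H. Kaplan and U. Zwick. Reachability and distance queries via 2-hop labels. *SIAM J. Comput.* 32, 2003.

[6] V. Dujmović, L. Esperet, C. Gavoille, G. Joret, P. Micek and P. Morin. Adjacency labelling for planar graphs (and beyond). *J. ACM* 68, 2021.

[7] V. Dujmović, C. Gavoille, G. Joret, P. Micek, P. Morin and D. R. Wood. Adjacency labelling for proper minor-closed graph classes. arXiv:2605.06616, 2026.

[8] D. Eppstein. Dynamic generators of topologically embedded graphs. SODA 2003.

[9] S. Felsner, T. Mészáros and P. Micek. Boolean dimension and tree-width. *Combinatorica* 40, 2020.

[10] J. Holm, E. Rotenberg and M. Thorup. Planar reachability in linear space and constant time. FOCS 2015.

[11] T. Kameda. On the vector representation of the reachability in planar directed graphs. *Inform. Process. Lett.* 3, 1975.

[12] S. Kannan, M. Naor and S. Rudich. Implicit representation of graphs. *SIAM J. Discrete Math.* 5, 1992.

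[13] J. Nešetřil and P. Pudlák. A note on Boolean dimension of posets. In *Irregularities of Partitions*, Springer, 1989.

[14] M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. *J. ACM* 51, 2004.

[15] M. Thorup and U. Zwick. Compact routing schemes. SPAA 2001.

## Appendix A. Proofs

### A.1 Proof of Lemma 5

Contract every strongly connected component, and give all its vertices the same label. Store the index of the weakly connected component in each label. We may now assume that the digraph is connected and acyclic.

Choose a vertex $r_0$, and let $L_0$ be the set of vertices that it reaches. Write $U_j=L_0\cup\dots\cup L_j$. For odd $j$, let $L_j$ consist of the vertices outside $U_{j-1}$ that reach $U_{j-1}$. For even $j>0$, let $L_j$ consist of the vertices outside $U_{j-1}$ that are reachable from $U_{j-1}$. The sets $L_j$ partition the vertices, and each $U_j$ is connected.

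No arc leaves $U_j$ if $j$ is even, and no arc enters $U_j$ if $j$ is odd. Hence every arc between two different sets goes from some $L_j$ with $j$ odd to $L_{j-1}$ or $L_{j+1}$. A dipath uses at most one such arc, so it stays within the sets that contain its ends.

Let $G_j$ be obtained from the subdigraph induced by $U_{j+1}$ by contracting $U_{j-1}$ to a vertex $r$. For $j=0$, add instead a new vertex $r$ and an arc from $r$ to $r_0$. If $j$ is odd, reverse all arcs. Then $G_j$ is a two-layer graph with $B=L_j\cup\{r\}$ and $A=L_{j+1}$. Since $r$ has no incoming arc, $G_j$ preserves reachability within $L_j\cup L_{j+1}$, up to the reversal.

A vertex of $L_j$ stores $j$, its label in $G_j$ and, if $j>0$, its label in $G_{j-1}$. Consider a query with $u\in L_i$ and $v\in L_{i'}$. The answer is negative unless $i=i'$, or $i$ is odd and $|i-i'|=1$. In these cases let $j=\min(i,i')$. If $j$ is even, then $v\in L_j$, and we ask whether $u\leadsto v$ in $G_j$. If $j$ is odd, then $u\in L_j$, and we ask whether $v\leadsto u$ in $G_j$. Theorem 4 covers both queries. ∎

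### A.2 Proof of Lemma 7

*1.* The path in $T^*$ between the two faces uses the dual of a boundary edge of $x$. The two faces lie on opposite sides of the fundamental cycle of this edge. So the given path meets that cycle, whose vertices lie in $S(x)$.

A neighbor of an interior vertex lies on a face of $x$. If it also lies on a face outside $x$, apply the first statement to the trivial path.

*2.* Let $w$ be exterior and let $w'$ be an ancestor of $w$. If $w\in S(x)$, then $w'\in S(x)$. Otherwise $w$ lies on a face outside $x$. If $w'$ does too, we are done. If not, the tree path from $w$ to $w'$ meets $S(x)$ by part 1, and so $w'\in S(x)$.

*3.* An end of a boundary edge of $x$ lies on a face in $x$ and on a face outside $x$. In both cases it is therefore exterior to $y$, and by part 2 so are its ancestors. If $y\subseteq x$, then a vertex on a face outside $x$ is also exterior to $y$. This gives the second statement.

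*4.* For each weighting, mark a weighted centroid of the subtree $x$, and then a weighted centroid of each of the at most three remaining components. Mark also the faces of $x$ that are incident with boundary edges. Finally, mark the branching nodes of the smallest subtree that contains the marked faces. In total $O(1)$ faces are marked.

The parts are the single marked faces and the components of unmarked faces. Such a component has at most a quarter of each weight. It is adjacent to at most two marked faces and to no boundary edge of $x$, so it is a region. Since $T^*$ has maximum degree at most three, there are $O(1)$ parts. ∎

### A.3 Proof of Lemma 8

For $e\in D(w)$ there is a dipath, inside the layer of $w$, between $w$ and the end of $e$ in that layer. Call it a *witness* for $(w,e)$. Every vertex $p$ on it satisfies $e\in D(p)\subseteq D(w)$.

*1.* Draw the dual cycle as a closed curve that separates $F$ from $B$. Suppose that $e_1,e_2,e_3,e_4$ appear in this cyclic order, with $e_1,e_3\in D(w)$ and $e_2,e_4\in D(w')$. Extend the four witnesses along their ports to the curve. The witnesses of $w$ join $e_1$ to $e_3$, and those of $w'$ join $e_2$ to $e_4$, on the same side of the curve.

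Hence a witness of $w$ shares a vertex $p$ with a witness of $w'$. Then $D(p)\subseteq D(w)$, and $D(p)$ contains $e_2$ or $e_4$.

*2.* A root path has at most one edge between the layers. A fundamental cycle thus has at most three such edges, and by parity at most two. When we follow the dual cycle, we enter or leave $x$ only by crossing the fundamental cycle of a boundary edge. This happens at most six times. So $Z(x)$ consists of at most three cyclic intervals, and hence of at most four linear ones.

*3.* If $w\in S(x)$, take $p=w$. Otherwise one end of a witness for $(w,e)$ lies on a face in $x$ and the other on a face outside $x$. Here we use that both ends of $e$ lie on the face assigned to $e$. By Lemma 7(1) the witness contains a vertex $p\in S(x)$. ∎

### A.4 Proof of Lemma 9

Assume $C(P)\neq\emptyset$. Choose $e^-,e^+\in C(P)$ so that $D_P(e^-)$ is smallest and $D_P(e^+)$ is largest. If these two sets are equal, then $D_P$ is constant. Otherwise we claim that $D_P$ is non-decreasing along each of the two cyclic arcs of $C(P)$ from $e^-$ to $e^+$.

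Suppose that $e$ precedes $e'$ on such an arc and $D_P(e')\subsetneq D_P(e)$. Then $D_P(e')$ contains $e^-$ and $e'$, but contains neither $e$ nor $e^+$. The ports $e^-,e,e',e^+$ are distinct and alternate between $D_P(e')$ and $C(P)\setminus D_P(e')$. This contradicts Lemma 8(1).

So $C(P)$ splits into at most three runs in the linear order, on each of which $D_P$ is monotone. Intersect these runs with the at most four pieces of $x$. ∎

### A.5 Proof of Lemma 10

At a leaf, the only basic block of a ladder is the ladder itself. Let $\Lambda$ be a ladder of a non-leaf node $y$, let $P$ be its track, and let $e_0$ be its first port.

For $e\in\Lambda$, let $y'$ be the child with $e\in Z(y')$. The set $D_\Lambda(e)$ is the trace of a vertex of $S(y)$, and this vertex is exterior to $y'$ by Lemma 7(3). By Lemma 8(3) there is a ladder $\sigma(e)\ni e$ of $y'$, with track in the same layer as $P$, such that
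$$D_{\sigma(e)}(e)\subseteq D_\Lambda(e).\tag{1}$$

The map $\sigma$ takes $O(1)$ values. For each value $\Lambda'$, let $f(\Lambda')$ be the last port of $\Lambda$ that is mapped to $\Lambda'$. The basic blocks of $\Lambda$ are $\Lambda$ itself and the sets $\Lambda\cap D_\Lambda(f(\Lambda'))$.

Fix $e\in\Lambda$, and write $\Lambda'=\sigma(e)$ and $f=f(\Lambda')$. The last inclusion of the lemma is (1). If $e_0\in D_\Lambda(e)$, then $\Lambda\subseteq D_\Lambda(e_0)\subseteq D_\Lambda(e)$, and $K=\Lambda$ works.

Assume then that $e_0\notin D_\Lambda(e)$, and let $K=\Lambda\cap D_\Lambda(f)$. Since $e$ does not come after $f$, we have $K\subseteq D_\Lambda(e)$. Also $K\supseteq\Lambda[f]$. If $e\in D_\Lambda(f)$, then $K\supseteq\Lambda[e]$ and we are done.

It remains to treat the case $e\notin D_\Lambda(f)$. By (1) applied to $f$, we have $e\notin D_{\Lambda'}(f)$. The traces on a track form a chain, so $D_{\Lambda'}(f)\subsetneq D_{\Lambda'}(e)$. Hence $f\in D_{\Lambda'}(e)$, and $f$ comes after $e$ in $\Lambda'$.

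Let $g\in\Lambda$ lie strictly between $e$ and $f$. The ports $e_0,e,g,f$ appear in this order in $\Lambda$, and all belong to $C(P)$. The trace $D_{\Lambda'}(e)$ contains $e$ and $f$, and by (1) it does not contain $e_0$. By Lemma 8(1) it must contain $g$.

Now $\Lambda'=C(P')\cap J$ for its track $P'$ and an interval $J$ containing $e$ and $f$. So $g\in\Lambda'$. Since $g$ lies between $e$ and $f$, we get $g\in\Lambda'[e]$. Therefore $\Lambda[e]\subseteq K\cup\Lambda'[e]$. ∎

### A.6 Proof of Lemma 11

We build the hierarchy level by level, using two weightings in Lemma 7(4). For the first, assign each vertex $w$ to one of its faces, and let it contribute $\varphi(w)$ to that face. A non-leaf node of level $j$ then has weight at most $4^{-j}$, which gives part 1.

The second weighting comes from *requests*. Each request concerns a port and is located at the face of that port. Once the nodes of level $k$ exist, we perform three steps.

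- *Issue.* For every tuple $(x,t,i,y,e)$ as in part 2, with $x$ of level $k$, create a request for $e$ of weight $(2b)^{-(k-i+1)}$. The anchors are defined, because $t$ is exterior to $y$: either $t\in S(x)$ and Lemma 7(3) applies, or $t$ lies on a face of $x$. Discard every request that is located in a leaf.
- *Serve.* For every request of weight at least 1, pin its port at the level-$k$ node containing it, and delete the request.
- *Split.* Partition every non-leaf node of level $k$ by Lemma 7(4), with the remaining requests as the second weighting. Then double the weight of every request.

A node $x$ issues at most $c$ requests for each value of $i$, where $c$ is a constant. A request issued with parameter $i$ that is located in a level-$k$ node $z$ comes from a level-$k$ node with the same level-$(i-1)$ ancestor as $z$. There are at most $b^{k-i+1}$ such nodes. So the new requests in $z$ have total weight at most
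$$\sum_{i=1}^{k}c\,b^{k-i+1}(2b)^{-(k-i+1)}\le c .$$

By induction, every non-leaf node holds requests of total weight at most $2c$ after the issue step. Indeed, a non-leaf child inherits at most $2\cdot 2c/4=c$ and receives at most $c$ more. Hence at most $2c$ ports are pinned at any node.

Finally, a request issued at level $k$ is served or lies in a leaf after at most $\lceil (k-i+1)\log(2b)\rceil$ further levels. Since $y$ has level $i$, part 2 follows. ∎

### A.7 Proof of Lemma 12

We first turn anchors into blocks.

**Claim A.** *Let $x,t,y,i,k$ be as in Lemma 11(2), and let $Y$ be a piece of $y$. Then $D(t)\cap Y$ is a union of blocks of nodes that lie on $O(1)$ downward paths from $y$, each of length $O(k-i+1)$.*

*Proof.* Let $g\in D(t)\cap Y$. By Lemma 8(3), $g$ lies in a ladder $\Lambda\subseteq Y$ of $y$ with $D_\Lambda(g)\subseteq D(t)$. Hence $\Lambda$ has an anchor $e$, and $g\in\Lambda[e]$. It therefore suffices to cover each such tail $\Lambda[e]$ by blocks contained in $D(t)\cap Y$.

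Apply Lemma 10 repeatedly with the same port $e$. This gives ladders $\Lambda=\Lambda_0,\Lambda_1,\dots$ along the path from $y$ towards $e$, and basic blocks $K_j\subseteq\Lambda_j$, with
$$\Lambda_j[e]\subseteq K_j\cup\Lambda_{j+1}[e],\qquad K_j\cup\Lambda_j[e]\subseteq D_{\Lambda_j}(e)\subseteq D(t).$$
Each $\Lambda_j$ lies in the piece of its node that contains $e$, and hence in $Y$.

By Lemma 11(2), after $O(k-i+1)$ steps we arrive at a leaf or at a node where $e$ is pinned. There $\Lambda_j[e]$ is itself a block, since a ladder of a leaf has only one port. □

Now fix $w$. Let $x_0,\dots,x_d$ be the path from the root of the hierarchy to the leaf given by Lemma 11(1). Let $\mathcal Y$ be the set of all pieces of all siblings of $x_1,\dots,x_d$. For $Y\in\mathcal Y$, let $i(Y)$ be the level of its node. The members of $\mathcal Y$ are $O(d)$ disjoint intervals, and they contain all ports outside $Z(x_d)$.

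The vertex $w$ is a track of $x_d$. So $D(w)\cap Z(x_d)$ is empty or is a ladder of $x_d$, and thus a block.

Let $1\le k<d$. For a track $P$ of $x_k$, let $E_P$ be the largest trace on $P$ that is contained in $D(w)$, or the empty set if there is none. By Lemma 8(3),
$$D(w)\setminus Z(x_k)\ \subseteq\ \bigcup_P E_P\ \subseteq\ D(w).\tag{2}$$

Call a piece $Y\in\mathcal Y$ with $i(Y)\le k$ *split at $k$* if, for some track $P$ of $x_k$, it meets both $E_P$ and $C(P)\setminus E_P$. Three disjoint intervals split by the same track would contain four alternating ports, contrary to Lemma 8(1). Hence only $O(1)$ pieces are split at each $k$.

Let $k(Y)$ be the least $k$ with $i(Y)\le k<d$ at which $Y$ is not split. Put $k(Y)=d$ if there is no such $k$. Counting the pairs $(Y,k)$ with $Y$ split at $k$ gives
$$\sum_{Y\in\mathcal Y}\bigl(k(Y)-i(Y)+1\bigr)=O(d).\tag{3}$$

We claim that $D(w)\cap Y$ is a union of sets $D(t)\cap Y$, where each $t$ is the top of a track of $x_{k(Y)}$. If $k(Y)=d$, take $t=w$. Otherwise each set $E_P\cap Y$ at level $k(Y)$ is empty or equals $C(P)\cap Y$. Since $Y$ is disjoint from $Z(x_{k(Y)})$, the claim follows from (2).

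Apply Claim A to each of these $O(1)$ tops, for every $Y\in\mathcal Y$. Let $N(w)$ consist of $x_0,\dots,x_d$ and all the resulting paths. This set is closed under ancestors, and its blocks cover $D(w)$ as required. By (3) it has $O(d+1)$ nodes, and $d\le1+\log(1/\varphi(w))$. ∎

### A.8 Proof of Lemma 13

The size bound follows from Lemma 12, since every node contributes $O(1)$ bits.

The decoder traverses the two stored subtrees in parallel. It reports **true** if some node of $N(u)\cap N(v)$ has a block that is contained in one of $D(u),D(v)$ and meets the other. Blocks are nonempty whenever they meet a set, so in this case the traces intersect and $u\leadsto v$.

Conversely, let $e\in D(u)\cap D(v)$. By Lemma 12, $e$ lies in a block $K\subseteq D(u)$ of a node $y\in N(u)$, and in a block $K'\subseteq D(v)$ of a node $y'\in N(v)$. Both nodes contain the face of $e$, so one is an ancestor of the other. By symmetry, assume that $y$ is an ancestor of $y'$. Then $y\in N(v)$. The block $K$ is contained in $D(u)$ and meets $D(v)$, so the decoder reports **true**. ∎

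### A.9 Proof of Lemma 14

Let $x(F)=x$. The node $x$ is not a leaf, because every vertex lies on at least two faces. The vertex $F$ lies on a face of some child $y$ of $x$ and is exterior to $y$. By Lemma 7(1), $F\in S(y)$. Islands are leaves of the spanning tree, so each frame contains at most six of them. Hence at most $6b$ islands have $x(F)=x$.

**Rungs.** Let $Q$ be a rail. We compare its vertices by their order along $Q$. Let $h$ be an out-neighbor of an island $F$ in $G^\circ$, and suppose that $h$ has an $F$-confined dipath to $Q$. Let $\alpha(h)$ be the first vertex of $Q$ that $h$ reaches by such a dipath. Fix one such dipath and prepend the arc $Fh$. We call the result the *rung* of $h$.

By the choice of $\alpha(h)$ and acyclicity, the rung meets $Q$ only in $\alpha(h)$. Also $\alpha(h)\neq r$. The last arc of the rung enters $Q$ from the left or from the right. Rungs that end at the last vertex of $Q$ count as left.

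For a side $\theta$, let $R(F,Q,\theta)$ be the set of ends of the rungs of $F$ that enter $Q$ from side $\theta$. When this set is nonempty and $Q,\theta$ are understood, denote its extreme vertices by $\mathrm{first}(F)$ and $\mathrm{last}(F)$.

**Claim B.** *Fix $Q$ and $\theta$, and let $x(F)$ be a proper ancestor of $x(F')$. Then no vertex of $R(F,Q,\theta)$ lies strictly between $\mathrm{first}(F')$ and $\mathrm{last}(F')$.*

*Proof.* Suppose that $q_1<q_2<q_3$, where $q_1$ and $q_3$ are the ends of rungs $\rho_1$ and $\rho_3$ of $F'$, and $q_2$ is the end of a rung $\rho_2$ of $F$, all from side $\theta$. Let $I$ be the set of vertices interior to $x(F')$. Then $F'\in I$ and $F\notin I$, and every vertex of $I$ is interior to $x(F)$.

The rungs $\rho_1$ and $\rho_3$ share only $F'$. Otherwise the second vertex of $\rho_3$ would have an $F'$-confined dipath to $q_1<q_3$. So $\rho_1$, $\rho_3$ and the part of $Q$ from $q_1$ to $q_3$ form a cycle $K$. Since $q_1\in I$, Lemma 7(2) shows that all later vertices of $Q$ are in $I$. Thus $K$ lies in $I$.

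Let $z$ be the last vertex of $\rho_2$ outside $I$, and let $\tau$ be the part of $\rho_2$ from $z$ to $q_2$. We check that $\tau$ meets $K$ only in $q_2$.

- It meets $Q$ only in $q_2$, and it does not contain $F'$.
- If it met $\rho_1$ in a vertex of $B$, then the second vertex of $\rho_2$ would have an $F$-confined dipath to $q_1<q_2$.
- If it met $\rho_3$ in a vertex of $B$, then the second vertex of $\rho_3$ would have an $F'$-confined dipath to $q_2<q_3$.

The last two situations contradict the definition of a rung.

The cycle $K$ enters $Q$ at $q_1$ from side $\theta$ and continues along $Q$. The path $\tau$ enters $Q$ at $q_2$ from the same side. Hence the last arc of $\tau$ and the arc of $Q$ entering $q_1$ lie on opposite sides of $K$. The part of $Q$ from $r$ to $q_1$ meets $K$ only in $q_1$. So $K$ separates $z$ from $r$.

However, by Lemma 7(2) the tree path from $z$ to $r$ avoids $I$, and hence avoids $K$. This is a contradiction. □

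**Weights.** Let $x(F)$ have level $i$, and let $x$ be a descendant of $x(F)$ of level $k>i$. For every rail of $x$ and every side, take the vertex $\mathrm{last}(F)$ and the vertices $\mathrm{first}(F')$ for all islands $F'$ with $x(F')$ strictly between $x(F)$ and $x$, whenever these are defined. We call them the *marks* of $(F,x)$. There are $O(k-i)$ of them.

Every vertex of $F\cup B$ starts with weight $1/(2n)$. For every $x$ as above, each mark of $(F,x)$ receives an additional weight $\delta(4b)^{-(k-i)}$. There are at most $b^{k-i}$ choices of $x$ at level $k$, so the additional weights sum to $O(\delta\sum_{a\ge1}a4^{-a})$. This is at most $1/2$ for a small absolute constant $\delta$, which defines $\varphi_F$. A mark $s$ of $(F,x)$ satisfies
$$\log(1/\varphi_F(s))=O(k-i).\tag{4}$$

**Proxies.** Fix $v\in B$, and let $x_0,\dots,x_d=x(v)$ be the ancestors of $x(v)$. We consider only islands $F$ with $x(F)$ among these nodes, and write $i(F)$ for the level of $x(F)$. For a rail $Q$, let $q$ be the last vertex of $Q$ that reaches $v$. An island *straddles* $(Q,\theta)$ if $\mathrm{first}(F)\le q<\mathrm{last}(F)$.

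Let $i(F)<k\le d$. Call $F$ *unresolved at $k$* if one of the following holds:

- $F\in S(x_k)$;
- for some rail $Q$ of $x_k$ and some side $\theta$, the island $F$ straddles $(Q,\theta)$, but no island $F'$ with $i(F)<i(F')<k$ does.

For fixed $k$, $Q$ and $\theta$, all islands of the second kind have the same level. Hence only $O(1)$ islands are unresolved at each $k$.

Let $k(F)$ be the least $k\in(i(F),d]$ at which $F$ is not unresolved. If there is no such $k$, set $X(v,F)=\{v\}$, which satisfies parts 1 and 2. This happens for $O(1)$ islands, since each of them has level $d$ or is unresolved at $d$. Together they contribute $O(\log n)$ to the sum in part 3.

Otherwise let $k=k(F)$. For every rail $Q$ of $x_k$ and every side $\theta$ such that $R(F,Q,\theta)$ has a vertex at or before $q$, we choose one proxy.

- If $\mathrm{last}(F)\le q$, choose $\mathrm{last}(F)$.
- If not, then $F$ straddles $(Q,\theta)$. So does some $F'$ with $i(F)<i(F')<k$, and we choose $\mathrm{first}(F')$.

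In both cases the proxy is a mark of $(F,x_k)$. It lies at or before $q$, so it reaches $v$, which gives part 1. Moreover, every vertex of $R(F,Q,\theta)$ at or before $q$ lies at or before the proxy. In the first case this is clear. In the second case such a vertex lies before $\mathrm{last}(F')$, and Claim B applies.

For part 2, let $h$ have an $F$-confined dipath to $v$. The island $F$ is exterior to $x_k$ and is not in $S(x_k)$, so it lies on a face outside $x_k$. The vertex $v$ is interior to $x_k$. By Lemma 7(1), applied to this dipath with the arc $Fh$ prepended, the dipath meets a rail $Q$ of $x_k$. It does so in a vertex that reaches $v$. Thus $h$ has a rung to $Q$ with $\alpha(h)\le q$, and $h$ reaches the proxy chosen for the side of this rung.

For part 3, by (4) the proxies of $F$ contribute $O(k(F)-i(F))$ to the sum. The island $F$ is unresolved at every level strictly between $i(F)$ and $k(F)$. There are $O(d+1)$ islands, and $O(1)$ of them are unresolved at each level. So the total is $O(d+1)=O(\log n)$. ∎

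### A.10 Proof of Lemma 15

A dipath that starts in $B$ stays in $B$, so the case $u\in B$ follows from Theorem 2. Let $u$ lie in an island $F$. Every dipath from $u$ stays in $F\cup B$, so $\mathcal L_F$ decides reachability from $u$ in $G$. The vertex $u$ reaches every $z_i$, and every proxy reaches $v$. Hence a positive answer is correct.

Suppose that $u\leadsto v$. Take a dipath from $u$ to $v$, and let $W$ be its part in $B$. The first vertex $h$ of $W$ is the head of a port of $F$.

If $W$ is not $F$-confined, consider its first vertex that is exterior to $x(F)$. In $G^\circ$ this vertex has an interior neighbor, namely $F$ or its predecessor on $W$. By Lemma 7(1) it lies on a rail of $x(F)$. The vertex $z_i$ of this rail lies at or before it, and so reaches $v$. The first test succeeds.

If $W$ is $F$-confined, then $v$ is interior to $x(F)$, so $x(F)$ is an ancestor of $x(v)$. By Lemma 14(2), $h$ reaches a proxy in $X(v,F)$, and so does $u$. The second test succeeds.

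The decoder parses two labels of $O(\log n)$ bits and makes $O(1)$ calls to the decoders of Theorem 2 and Lemma 13. This takes time $O(\log n)$. ∎

### A.11 Proof of Corollary 16

Append a unique identifier of $\lceil\log n\rceil$ bits to each label of Theorem 1. Take as vertices all binary strings of length at most the resulting size. Put an arc from one string to a different one whenever the decoder accepts the pair. This digraph has $n^{O(1)}$ vertices. The labels of any $n$-vertex planar digraph induce its transitive closure. ∎

### A.12 Proof of Corollary 17

Contraction does not increase the genus. The reduction of Appendix A.1 therefore yields graphs $G_j$ of genus at most $g$ that satisfy Definition 3, except possibly for planarity.

Take a layered spanning tree of $G_j$. In a connected graph of orientable genus at most $g$ with any rooted spanning tree, there are at most $2g$ non-tree edges such that deleting the root paths to their ends leaves a planar graph. This is the tree-cotree decomposition [8]. These root paths split into at most $8g$ dipaths.

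For each such dipath, every vertex stores the position of the first vertex that it reaches and of the last vertex that reaches it. A dipath from $u$ to $v$ that meets one of them exists if and only if the position stored by $u$ is at most the one stored by $v$. All other dipaths lie in the planar remainder, which we label by Theorem 1. The total size is $O((g+1)\log n)$. ∎
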